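\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SFM}{\operatorname{SFM}}
\newcommand{\EC}{\operatorname{EC}}
\newcommand{\Cut}{\operatorname{\mathsf{Cut}}}
\newcommand{\Elim}{\operatorname{\mathsf{Eliminate}}}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1:}}

\title{Terminal Elimination and Deterministic Algorithms for\\
Global Connectivity in Symmetric (Bi-)Submodular Functions}
\author{Claude}
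\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chekuri and Quanrud reduced the global minimum cut problem for symmetric bisubmodular functions to minimum cut computations between prescribed terminal sets. For $k$ terminals, their reduction costs about $\log^2 k$ such computations and succeeds with constant probability. Deterministic reductions of comparable efficiency have been available for graphs, where they depend on graph decompositions.

We give a deterministic reduction in the general setting. Its overhead is $O(\log^3 k)$, and it drops to $O(\log k)$ when the cut subroutine has polynomially superlinear cost, as do all known algorithms for submodular function minimization. It follows that a nontrivial minimizer of a symmetric submodular function can be found deterministically with $O(n^2\log^2 n)$ value queries, or in polynomial time with $O(n^2\log(nM)\log n)$ queries if the values are integers bounded by $M$. The best previous deterministic bound was Queyranne's $O(n^3)$, and the new bounds also improve on the randomized ones. We further obtain deterministic almost-linear time algorithms for minimum cut in weighted hypergraphs and for element connectivity.
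\end{abstract}

\section{Introduction}

We study deterministic algorithms for global connectivity problems. In a basic version we have a value oracle for a function $f:2^V\to\RR$ that is \emph{submodular}, meaning $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$, and \emph{symmetric}, meaning $f(X)=f(V\setminus X)$. We are also given a set $R\subseteq V$ of $k\ge2$ terminals. The task is to minimize $f(X)$ over the sets $X$ that contain some but not all of the terminals. For $R=V$ this asks for a nontrivial minimizer of $f$. For the cut function of a graph or hypergraph it is the subset (or Steiner) minimum cut problem. Throughout, $n=|V|$. If we knew one terminal on each side of an optimal cut, a single call to submodular function minimization, or to maximum flow, would finish the job. Trying the possibilities takes $k-1$ calls, and the question is how much of this factor can be saved.

\topic{Isolating cuts}
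Li and Panigrahi~\cite{LP20}, and independently Abboud, Krauthgamer and Trabelsi~\cite{AKT21}, showed that in a graph the minimum cuts separating each terminal from all the others can be found together at the cost of $O(\log k)$ maximum flows. A random subset of $R$ of the right density has, with constant probability, exactly one member on the smaller side of an optimal cut and at least one on the other side. Trying $O(\log k)$ densities therefore finds the optimum. Chekuri and Quanrud~\cite{CQ21} extended this argument to symmetric bisubmodular functions, and Mukhopadhyay and Nanongkai~\cite{MN21} independently extended it to symmetric submodular functions. The overhead in~\cite{CQ21} is $O(\log^2k)$ for constant success probability, and hence $O(\log^2k\log n)$ for high probability. With almost-linear time maximum flow~\cite{CKL22}, it gives randomized almost-linear time algorithms for hypergraph connectivity and element connectivity.

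\topic{Deterministic algorithms}
For graphs the sampling step can be removed. Li and Panigrahi~\cite{LP20} thin out the terminals by expander decomposition, and Ding and Li~\cite{DL24} use another graph decomposition to solve Steiner minimum cut with polylogarithmically many maximum flows and near-linear additional time. Global minimum cut in graphs has a deterministic near-linear time algorithm~\cite{HLRW24}. These tools have no evident counterpart for general symmetric submodular functions. For example, sparsest cut cannot be approximated within $o(\sqrt{n/\log n})$ with polynomially many value queries~\cite{SF11}.

Beyond graphs, the best deterministic bounds come from ordering and contraction. Queyranne's algorithm~\cite{Que98} makes $O(n^3)$ queries, as do the later algorithms of Nagamochi~\cite{Nag10} and of Iwata and Konno~\cite{IK26}. Fox and Woodruff~\cite{FW26} recently noted that no deterministic algorithm with $o(n^3)$ queries is known. For weighted hypergraphs of total size $p$, the same approach takes $O(pn+n^2\log n)$ time~\cite{KW96,MW00,Que98}.

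\topic{Eliminating terminals}
To \emph{eliminate} a terminal $r$, compute a minimum cut between $r$ and all remaining terminals, and then stop treating $r$ as a terminal. If we continue until one terminal is left, one of the computed cuts is optimal, whatever the order. This observation is classical. It underlies the algorithm of Hao and Orlin~\cite{HO94}, and Kolmogorov~\cite{Kol22} studied divide-and-conquer algorithms that compute such \emph{ordered cuts} for a prescribed order.

We choose the order adaptively so that the cuts are cheap to compute. Split the terminals into two halves and compute a minimum cut between them. The uncrossing argument of~\cite{LP20,CQ21} gives two disjoint regions, and terminals of either half can be eliminated by working inside its region, as long as the other half is left intact. We enter the smaller region, recursively eliminate a \emph{small fraction} of its terminals, return, and split again. Each level of the recursion at least halves the region. The number of terminals falls by slightly more than half, because some have been eliminated in the meantime, but this loss is additive over the levels. As a result we can eliminate $\Omega(k/\log k)$ terminals with $O(\log k)$ levels of subproblems, each level having total size $O(n)$. The uncrossing is borrowed, and the new ingredient is this schedule.

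\subsection{Contributions and Results}

We write $\SFM(n)$ for the time to minimize a submodular function on at most $n$ elements, including the time spent on value queries. We write $\EC(m)$ for the time to find a minimum $(s,t)$-cut in a directed graph with $m$ arcs, and assume that $\EC(m)/m$ is nondecreasing and $\EC(2m)=O(\EC(m))$. Both refer to deterministic algorithms.

\topic{Connectivity of bisubmodular functions}
Our main result holds in the lattice framework of~\cite{CQ21}. Theorem~\ref{thm:main} is the precise statement.

\begin{theorem}[Informal]
Let $f$ be a symmetric bisubmodular function on an instance of size $n$ with $k$ terminals. Suppose that a minimum cut between two given terminal sets, inside a given region of size $x$, can be found in time $\tau(x)$. Then a minimum cut among all those that separate the terminals can be found deterministically in time
\begin{enumerate}
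\item $O(\tau(n)\log^3k)$, if $\tau(x)/x$ is nondecreasing;
\item $O(\tau(n)\log k)$, if $\tau(x)/x^{1+\delta}$ is nondecreasing for a fixed $\delta>0$.
\end{enumerate}
\end{theorem}

The first bound is no larger than the high-probability bound of~\cite{CQ21}, although it exceeds their constant-probability bound by a factor of $\log k$. The second is smaller than both.

\topic{Symmetric submodular functions}
The second case is the relevant one in the value oracle model.

\begin{theorem}\label{thm:sfm}
Let $f:2^V\to\RR$ be symmetric and submodular, and let $R\subseteq V$ have $k\ge2$ elements. If $\SFM(x)/x^{1+\delta}$ is nondecreasing for a fixed $\delta>0$, then a minimum $f$-cut separating $R$ can be found deterministically in $O(\SFM(n)\log k)$ time.
\end{theorem}

\begin{corollary}\label{cor:queries}
A minimum $f$-cut separating $R$, and in particular a nontrivial minimizer of $f$, can be found deterministically
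\begin{enumerate}
\item with $O(n^2\log(nM)\log k)$ value queries and $\operatorname{poly}(n,\log M)$ additional time, if $f$ takes integer values in $[-M,M]$ for a given $M\ge1$;
\item with $O(n^2\log n\log k)$ value queries and exponential additional time, for arbitrary real values.
\end{enumerate}
\end{corollary}

To our knowledge these are the first subcubic deterministic query bounds for the problem. For $R=V$ they also save a factor of $\log n$ over the randomized bounds that~\cite{CQ21} gives with constant success probability, and a factor of $\log^2n$ over those with high probability.

\topic{Element connectivity}
Here the vertices of a graph are divided into terminals $T$ and non-terminals, and a cut may remove edges and non-terminals. For general weights, the previous deterministic algorithm uses $O(|T|)$ maximum flows~\cite{CRX15}.

\begin{theorem}\label{thm:elem}
In a graph with $m$ edges and nonnegative weights on its edges and non-terminals, the minimum element cut separating a set $R\subseteq T$ of $k\ge2$ terminals can be computed deterministically in $O(\EC(m)\log^3k)$ time. For integer weights at most $W$, where $W\ge2$, the time is $m^{1+o(1)}\log W$.
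\end{theorem}

\topic{Hypergraph connectivity}
For polynomially bounded weights, the following replaces the $O(pn+n^2\log n)$ bound by an almost-linear one, with no restriction on the rank.

\begin{theorem}\label{thm:hyper}
In a hypergraph with nonnegative weights and total size $p=\sum_e|e|$, the minimum cut separating a set $R$ of $k\ge2$ vertices can be computed deterministically in $O(\EC(p)\log^3k)$ time. For integer weights at most $W$, where $W\ge2$, the time is $p^{1+o(1)}\log W$.
\end{theorem}

For ordinary graphs, a deterministic reduction with polylogarithmic overhead was already known~\cite{DL24}. In that case Theorem~\ref{thm:hyper} gives a short new proof that needs no graph decomposition.

\topic{Limits of the approach}
Symmetry cannot be dropped. For general submodular functions, even a randomized reduction of this kind needs subproblems of total size $\Omega(n^2)$ (Proposition~\ref{prop:lower}). We do not derandomize the global vertex connectivity algorithms of~\cite{CQ21}, where a terminal may itself lie in the separator. Nor do we obtain a strongly polynomial algorithm with $o(n^3)$ queries.

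\topic{Organization}
Section~\ref{sec:main} proves the main theorem and its consequences for symmetric submodular functions. Sections~\ref{sec:elem} and~\ref{sec:hyper} treat element connectivity and hypergraphs. Section~\ref{sec:lower} contains the lower bound.

\section{Terminal Elimination, Symmetric Bisubmodular Functions, and Lattices}\label{sec:main}

We first recall the framework of~\cite{CQ21}. A \textbf{set-pair} over a finite set $V$ is an ordered pair of subsets of $V$. We use a script letter for the pair and the matching roman letter for its components, as in $\cX=(X,X')$. Define
\[
\cX\vee\cY=(X\cup Y,\;X'\cap Y'),\qquad
\cX\wedge\cY=(X\cap Y,\;X'\cup Y'),\qquad
\cX^T=(X',X).
\]
Write $\cX\preceq\cY$ if $X\subseteq Y$ and $X'\supseteq Y'$. Then $\vee$ and $\wedge$ are the least upper and greatest lower bounds for $\preceq$, and $(\cX\vee\cY)^T=\cX^T\wedge\cY^T$.

Throughout this section $\cV$ is a \textbf{symmetric, pairwise disjoint crossing lattice}. That is, $\cV$ is a family of set-pairs closed under these three operations, and $X\cap X'=\emptyset$ for all $\cX\in\cV$. The function $f:\cV\to\RR$ is \textbf{symmetric and bisubmodular}:
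\[
f(\cX)=f(\cX^T),\qquad f(\cX)+f(\cY)\ge f(\cX\vee\cY)+f(\cX\wedge\cY)
\qquad\text{for all }\cX,\cY\in\cV.
\]
The example to keep in mind is $\cV=\{(X,V\setminus X):X\subseteq V\}$ with a symmetric submodular set function. There $\vee$, $\wedge$ and the transpose are union, intersection and complement.

A member $\cX\in\cV$ is an \textbf{$(A,B)$-cut} if $A\subseteq X$ and $B\subseteq X'$. We fix a set $R\subseteq V$ of $k\ge2$ terminals and make two assumptions.
\begin{itemize}
\item[(A1)] For every $A\subseteq R$ there is an $(A,R\setminus A)$-cut in $\cV$.
\item[(A2)] Every $\cX\in\cV$ satisfies $R\subseteq X\cup X'$.
\end{itemize}
An \textbf{$R$-cut} is an $(A,R\setminus A)$-cut for some $\emptyset\ne A\subsetneq R$, and we seek an $R$-cut of minimum value. Assumption (A2) only discards set-pairs that cut no partition of $R$; the remaining ones are closed under the three operations. Let $\top$ be the greatest element of $\cV$. By (A1), its first component contains $R$.

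\topic{The oracle}
For $\cU\in\cV$ and disjoint $A,B\subseteq R\cap U$, the call $\Cut(\cU,A,B)$ returns an $(A,B)$-cut $\cX\preceq\cU$ of minimum value. Ties may be broken arbitrarily. Such a cut exists, because $\cY\wedge\cU$ is feasible for any $(A,R\setminus A)$-cut $\cY$. The reduction in~\cite{CQ21} uses two oracles, one for arbitrary $A,B$ with $\cU=\top$, and one for a single terminal inside a given $\cU$. Ours is their common generalization. In each application below, all three are the same minimization or flow problem.

To measure cost, fix positive integer weights $\mu(v)$ for $v\in V$, and call $\mu(U)=\sum_{v\in U}\mu(v)$ the \textbf{size} of $\cU$. Let $\tau(x)\ge x$ bound the time of a call in which $\cU$ has size $x$. This includes computing $f(\cX)$, forming $\cX^T\wedge\cU$, and listing the first components of $\cX$ and $\cX^T\wedge\cU$. Second components may be kept implicit. We assume that, for some $\delta\in[0,1]$,
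\begin{equation}\label{eq:growth}
\tau(x)/x^{1+\delta}\text{ is nondecreasing for }1\le x\le\mu(V).
\end{equation}

\subsection{Elimination sequences and cells}

\begin{definition}
An \textbf{elimination sequence} is an ordering $r_1,\dots,r_k$ of $R$ together with, for each $i<k$, a minimum $(\{r_i\},\{r_{i+1},\dots,r_k\})$-cut $\cY_i\in\cV$.
\end{definition}

\begin{lemma}\label{lem:sequence}
In any elimination sequence, a cut $\cY_i$ of least value is a minimum $R$-cut.
\end{lemma}

\begin{proof}
Each $\cY_i$ separates $r_i$ from $r_k$, so it is an $R$-cut by (A2). Let $\cS$ be a minimum $R$-cut. After transposing if necessary, $r_k\in S'$. Let $i<k$ be the largest index with $r_i\in S$. Then $r_{i+1},\dots,r_k\in S'$, and so $f(\cY_i)\le f(\cS)$.
\end{proof}

The algorithm maintains the set $Q\subseteq R$ of \textbf{active} terminals, namely those not yet eliminated. The next definition describes a region in which a group of active terminals can be handled on its own.

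\begin{definition}
Let $\cU\in\cV$ and $C\subseteq Q$. The pair $(\cU,C)$ is a \textbf{cell} for $Q$ if
\begin{itemize}
\item[(C1)] $\cU$ is a $(C,Q\setminus C)$-cut, and
\item[(C2)] $f(\cS\wedge\cU)\le f(\cS)$ for every $\cS\in\cV$ with $Q\setminus C\subseteq S'$.
\end{itemize}
\end{definition}

The pair $(\top,Q)$ is always a cell for $Q$. A cell survives the elimination of its own terminals, and these eliminations can be carried out locally.

\begin{lemma}\label{lem:local}
Let $(\cU,C)$ be a cell for $Q$.
\begin{enumerate}
\item For any $Z\subseteq C$, the pair $(\cU,C\setminus Z)$ is a cell for $Q\setminus Z$.
\item For any $r\in C$, $\Cut(\cU,\{r\},C-r)$ is a minimum $(\{r\},Q-r)$-cut in $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing $Z$ from both $C$ and $Q$ leaves $Q\setminus C$ unchanged, which gives the first claim. For the second, let $\cY$ be the returned cut. Since $\cY\preceq\cU$, we have $Y'\supseteq U'\supseteq Q\setminus C$, so $\cY$ is an $(\{r\},Q-r)$-cut. Let $\cS$ be any $(\{r\},Q-r)$-cut. Then $\cS\wedge\cU$ is feasible for the oracle call, and (C2) gives $f(\cY)\le f(\cS\wedge\cU)\le f(\cS)$.
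\end{proof}

One oracle call splits a cell in two. This is the uncrossing behind the isolating cut lemma~\cite{LP20,CQ21}, applied to groups of terminals.

\begin{lemma}\label{lem:split}
Let $(\cU,C)$ be a cell for $Q$, let $(A,B)$ be a partition of $C$, and let $\cX=\Cut(\cU,A,B)$. Put $\cU_A=\cX$ and $\cU_B=\cX^T\wedge\cU$. Then $(\cU_A,A)$ and $(\cU_B,B)$ are cells for $Q$, and $\mu(U_A)+\mu(U_B)\le\mu(U)$.
\end{lemma}

\begin{proof}
Let $D=Q\setminus C$, so that $D\subseteq U'\subseteq X'$. We have $\cU_A=(X,X')$ and $\cU_B=(X'\cap U,\,X\cup U')$. Hence $\cU_A$ is an $(A,B\cup D)$-cut and $\cU_B$ is a $(B,A\cup D)$-cut, which is (C1) for both. The sets $X$ and $X'\cap U$ are disjoint subsets of $U$, which gives the size bound.

For (C2), take $\cS\in\cV$ with $D\subseteq S'$, and let $\cS_1=\cS\wedge\cU$. Then $f(\cS_1)\le f(\cS)$, because $(\cU,C)$ is a cell.

Suppose that $B\subseteq S'$ as well. Then $\cS_1\vee\cX$ is an $(A,B)$-cut and $\cS_1\vee\cX\preceq\cU$, so its value is at least $f(\cX)$. Therefore
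\[
f(\cS\wedge\cU_A)=f(\cS_1\wedge\cX)\le f(\cS_1)+f(\cX)-f(\cS_1\vee\cX)\le f(\cS_1)\le f(\cS).
\]

Suppose instead that $A\subseteq S'$. Then $(\cS_1\vee\cX^T)^T=\cS_1^T\wedge\cX$ is an $(A,B)$-cut and $\cS_1^T\wedge\cX\preceq\cX\preceq\cU$. By symmetry, $f(\cS_1\vee\cX^T)\ge f(\cX)=f(\cX^T)$. Therefore
\[
f(\cS\wedge\cU_B)=f(\cS_1\wedge\cX^T)\le f(\cS_1)+f(\cX^T)-f(\cS_1\vee\cX^T)\le f(\cS_1)\le f(\cS).\qedhere
\]
\end{proof}

Eliminating terminals of $A$ may destroy the cell of $B$, and vice versa. We therefore use only one of the two cells before splitting again.

\subsection{Eliminating many terminals}

The recursion is indexed by a height $h\ge0$. A call of height $h\ge1$ makes $b_h\in\{2,3\}$ recursive calls. With two calls, the total size of the subproblems does not grow from one level to the next. With three it may grow, but a larger fraction of the terminals is eliminated, and a superlinear $\tau$ lets us afford this more often. Set
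\[
L=\min\{\lceil1/\delta\rceil,\lceil\log_2k\rceil\},\qquad
b_h=\begin{cases}3&\text{if $L$ divides $h$,}\\2&\text{otherwise,}\end{cases}
\]
where $1/0=\infty$. A call of height $h$ requires $K_h$ terminals and eliminates $d_h$ of them, where
\[
d_0=K_0=1,\qquad d_h=b_h\,d_{h-1},\qquad K_h=2K_{h-1}+(b_h-1)\,d_{h-1}.
\]

\begin{lemma}\label{lem:numbers}
For all $h\ge0$ we have $2^h\le d_h\le K_h\le2L\,d_h$.
\end{lemma}

\begin{proof}
The first two inequalities are immediate by induction. Let $\rho_h=K_h/d_h$. Then
\[
\rho_h=\rho_{h-1}+\tfrac12\quad\text{if }b_h=2,\qquad
\rho_h=\tfrac23(\rho_{h-1}+1)\quad\text{if }b_h=3.
\]
We have $\rho_0=1\le L+1$. Suppose that $h$ is a multiple of $L$ and $\rho_h\le L+1$. For $0\le j\le L-1$ we get $\rho_{h+j}\le L+1+\frac{L-1}{2}=\frac{3L+1}{2}\le2L$. Also $\rho_{h+L}\le\frac23\cdot\frac{3L+3}{2}=L+1$, which continues the induction.
\end{proof}

In the following procedure, $Q$ is a global variable and $C$ is local to the call.

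\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
$\Elim(\cU,C,h)$ \hfill\emph{$(\cU,C)$ is a cell for $Q$, and $|C|\ge K_h$.}
\begin{enumerate}
\item If $h=0$, pick any $r\in C$, record $r$ with the cut $\Cut(\cU,\{r\},C-r)$, delete $r$ from $Q$, and return.
\item Otherwise, repeat the following $b_h$ times.
\begin{enumerate}
\item Partition $C$ into sets $A$ and $B$ whose cardinalities differ by at most one.
\item Let $\cX=\Cut(\cU,A,B)$, $\;\cU_A=\cX$, and $\cU_B=\cX^T\wedge\cU$.
\item If $\mu(U_A)\le\mu(U_B)$, call $\Elim(\cU_A,A,h-1)$.\\ Otherwise call $\Elim(\cU_B,B,h-1)$.
\item Replace $C$ by $C\cap Q$.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:correct}
Let $(\cU,C)$ be a cell for $Q$ with $|C|\ge K_h$. Then $\Elim(\cU,C,h)$ deletes exactly $d_h$ terminals from $Q$, all belonging to $C$. Each deleted terminal $r$ is recorded with a minimum $(\{r\},Q-r)$-cut, where $Q$ is the active set just before $r$ is deleted.
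\end{lemma}

\begin{proof}
We use induction on $h$. The case $h=0$ is Lemma~\ref{lem:local}(2). For $h\ge1$, we show that at the start of iteration $i\in\{1,\dots,b_h\}$ the current pair $(\cU,C)$ is a cell for the current $Q$, and that exactly $(i-1)d_{h-1}$ terminals have been removed from $C$. This holds for $i=1$. If it holds for $i$, then
\[
|C|\ge K_h-(b_h-1)d_{h-1}=2K_{h-1},
\]
so $A$ and $B$ each have at least $K_{h-1}$ terminals. By Lemma~\ref{lem:split}, the recursive call is made on a cell. By induction it deletes exactly $d_{h-1}$ terminals of $C$ and records correct cuts for them. By Lemma~\ref{lem:local}(1), $(\cU,C)$ is again a cell after step 2(d). After all $b_h$ iterations, $b_hd_{h-1}=d_h$ terminals have been deleted.
\end{proof}

\begin{lemma}\label{lem:cost}
Under the hypotheses of Lemma~\ref{lem:correct}, $\Elim(\cU,C,h)$ makes at most $3d_h$ oracle calls and takes $O(L\,\tau(\mu(V)))$ time.
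\end{lemma}

\begin{proof}
The recursion tree has $d_h$ leaves, and every internal node has at least two children. There is one oracle call for each leaf and one for each edge, so there are at most $3d_h$ calls.

Consider depth $j$ of the tree, where $0\le j\le h$. Among $j$ consecutive integers, at most $\lceil j/L\rceil$ are multiples of $L$. The number of nodes at depth $j$ is thus
\[
b_hb_{h-1}\cdots b_{h-j+1}\le2^j(3/2)^{1+j/L}.
\]
By Lemma~\ref{lem:split} and step 2(c), each of these nodes has a cell of size at most $\mu(V)/2^j$. A node makes at most three oracle calls, and its other work is linear in the size of its cell. By~\eqref{eq:growth}, it takes $O(2^{-j(1+\delta)}\tau(\mu(V)))$ time. The total time is therefore
\[
O\big(\tau(\mu(V))\big)\cdot\sum_{j=0}^h(3/2)^{j/L}\,2^{-j\delta}.
\]
If $L=\lceil\log_2k\rceil$, then $h\le L$, because $2^h\le K_h\le k$. Each term is then at most $3/2$, and the sum is at most $\frac32(L+1)$. Otherwise $L=\lceil1/\delta\rceil$, so $\delta\ge1/L$. The $j$th term is then at most $(3/4)^{j/L}$, and the sum is at most $L\sum_{i\ge0}(3/4)^i=4L$.
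\end{proof}

\subsection{Computing global minimum cuts}

\begin{theorem}\label{thm:main}
Let $\cV$ be a symmetric, pairwise disjoint crossing lattice over $V$, let $f:\cV\to\RR$ be symmetric and bisubmodular, and let $R\subseteq V$ be a set of $k\ge2$ terminals satisfying (A1) and (A2). Suppose that the cost $\tau$ of the oracle $\Cut$ satisfies~\eqref{eq:growth}. Then a deterministic algorithm computes an elimination sequence and a minimum $R$-cut, with at most $3(k-1)$ oracle calls, in time
\[
O\Big(\tau(\mu(V))\cdot\log k\cdot\min\{1/\delta,\ \log k\}^2\Big).
\]
In particular, the time is $O(\tau(\mu(V))\log^3k)$ for $\delta=0$, and $O(\tau(\mu(V))\log k)$ for fixed $\delta>0$.
\end{theorem}

\begin{proof}
Start with $Q=R$. While $|Q|\ge2$, perform a \emph{round}: take the largest $h$ with $K_h<|Q|$, which exists since $K_0=1$, and call $\Elim(\top,Q,h)$.

By Lemma~\ref{lem:correct}, a round deletes $d_h$ terminals, and $1\le d_h\le K_h<|Q|$. The process therefore stops with exactly one active terminal. By the same lemma, the deleted terminals in order, followed by the survivor, form an elimination sequence with the recorded cuts. Lemma~\ref{lem:sequence} then gives a minimum $R$-cut.

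By the maximality of $h$ and Lemma~\ref{lem:numbers}, at the start of each round
\[
|Q|\le K_{h+1}\le2L\,d_{h+1}\le6L\,d_h.
\]
Each round thus deletes at least a $1/(6L)$ fraction of the active terminals, and there are $O(L\log k)$ rounds. By Lemma~\ref{lem:cost}, the total time is $O(L^2\log k\cdot\tau(\mu(V)))$, and there are at most three oracle calls per deleted terminal.
\end{proof}

The assumption $\tau(x)\ge x$ was used only to absorb bookkeeping. The same bound holds when $\tau$ counts another resource consumed only by the oracle, such as value queries.

\subsection{Symmetric submodular functions}

\begin{proof}[Proof of Theorem~\ref{thm:sfm}]
Let $\cV$ consist of the pairs $(X,V\setminus X)$, each with value $f(X)$, and let $\mu\equiv1$. Assumptions (A1) and (A2) clearly hold. The call $\Cut(\cU,A,B)$ amounts to minimizing the submodular function
\[
g(Z)=f(A\cup Z)-f(A),\qquad Z\subseteq U\setminus(A\cup B).
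\]
Its ground set has at most $|U|$ elements, and each evaluation costs one query to $f$. We may therefore take $\tau(x)=O(\SFM(x))$ in Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:queries}]
We apply Theorem~\ref{thm:main} in the same way, with $\tau$ counting queries and $\delta=1$.

For the first bound we use the standard cutting plane approach (see~\cite{LSW15}), with Vaidya's deterministic method~\cite{Vai96}. Given a convex function on $[0,1]^x$, this method finds a point whose value exceeds the minimum by at most $\alpha$ times the range of the function. It uses $O(x\log(2x/\alpha))$ value and subgradient evaluations and $\operatorname{poly}(x,\log(1/\alpha))$ additional time. Apply it to the Lov\'asz extension of $g$. This function has range at most $2M$, it has the same minimum as $g$, and its value and a subgradient at a point cost $O(x)$ queries. With $\alpha=1/(4M)$ the error is at most $1/2$. The value of the extension at a point is an average of $g$ over the level sets of that point. Since $g$ is integral, the best level set is an exact minimizer. Hence $\tau(x)=O(x^2\log(2xM))$. There are $O(k)$ oracle calls, so the additional time is polynomial.

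For the second bound we use Jiang's deterministic exponential-time algorithm~\cite{Jia22}, which minimizes any real-valued submodular function on $x$ elements with $\tau(x)=O(x^2\log(2x))$ queries.
\end{proof}

\section{Element connectivity}\label{sec:elem}

Let $G=(T\cup N,E)$ be an undirected graph with terminals $T$, non-terminals $N$, and nonnegative weights $w$ on $N\cup E$. For $R\subseteq T$, we seek a minimum weight subset of $N\cup E$ whose removal disconnects some two vertices of $R$. We assume that there are no isolated vertices, since these are trivial to handle.

Call an instance \textbf{normal} if no two terminals are adjacent and only non-terminals may be removed. Subdividing each edge $e$ by a new non-terminal of weight $w(e)$ produces an equivalent normal instance with twice as many edges. We need the following theorem of van den Brand et al.~\cite{BCK23}: a maximum flow, and hence a minimum $(s,t)$-cut, in a directed graph with $m$ arcs and integer capacities at most $W\ge2$ can be computed deterministically in $m^{1+o(1)}\log W$ time.

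\begin{lemma}\label{lem:normal}
A normal instance with $m$ edges and $|R|=k\ge2$ can be solved deterministically in $O(\EC(m)\log^3k)$ time. For integer weights at most $W\ge2$, the time is $m^{1+o(1)}\log W$.
\end{lemma}

\begin{proof}
Let $V=T\cup N$. As in~\cite{CQ21}, let $\cV$ consist of the pairs $(X,X')$ of disjoint vertex sets such that no edge joins $X$ to $X'$ and $T\subseteq X\cup X'$. Define $f(X,X')=w(V\setminus(X\cup X'))$.

To check the hypotheses of Theorem~\ref{thm:main}, encode a pair by labeling each vertex $+1$, $-1$ or $0$ according to whether it is in $X$, in $X'$, or in neither. The operations $\vee$ and $\wedge$ take the maximum and the minimum of the labels, and the transpose negates them. Membership in $\cV$ says that adjacent labels differ by at most one and that terminals have nonzero labels. All three operations preserve these conditions. At each vertex, passing from two labels to their maximum and minimum preserves the number of zeros. So $f$ satisfies the bisubmodular inequality with equality, and it is clearly symmetric. Assumption (A2) is part of the definition. Assumption (A1) holds because $(A,T\setminus A)\in\cV$ for every $A\subseteq R$. The greatest element is $\top=(V,\emptyset)$.

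Every $R$-cut $(X,X')$ gives a separator $V\setminus(X\cup X')\subseteq N$ of weight $f(X,X')$. Conversely, suppose that $Z\subseteq N$ disconnects $r$ from $r'$, where $r,r'\in R$. Taking $X$ to be the component of $r$ in $G-Z$ and $X'=V\setminus(X\cup Z)$ gives an $R$-cut of value $w(Z)$. It therefore suffices to find a minimum $R$-cut.

It remains to implement $\Cut(\cU,A,B)$. Let $\Gamma(X)$ denote the set of vertices outside $X$ with a neighbor in $X$. For a first component $X\subseteq U$, the best second component is $V\setminus(X\cup\Gamma(X))$. This set contains $U'$, since no edge joins $U$ to $U'$. The oracle must therefore
\begin{equation}\label{eq:local}
\text{minimize }w(\Gamma(X))\quad\text{subject to}\quad A\subseteq X\subseteq U\setminus B,\quad\Gamma(X)\subseteq N.
\end{equation}
Form a graph $G_U$ from the vertices $U\cup\Gamma(U)$ and the edges of $G$ with an endpoint in $U$, and add a new vertex $t$ adjacent to all of $\Gamma(U)$. If $X$ is feasible for~\eqref{eq:local}, then $\Gamma(X)$ is a set of non-terminals separating $A$ from $B\cup\{t\}$ in $G_U$. Conversely, let $Z\subseteq N$ be such a separator, and let $X$ be the set of vertices reachable from $A$ in $G_U-Z$. Then $X$ avoids $B$, and it avoids $\Gamma(U)$ because those vertices are adjacent to $t$. Hence $X\subseteq U\setminus B$. Since $G_U$ contains all edges of $G$ at $U$, we have $\Gamma(X)\subseteq Z$. Thus~\eqref{eq:local} is a minimum vertex separator problem in $G_U$.

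We solve it by one directed minimum cut computation, after splitting each vertex into an in-copy and an out-copy in the usual way. Arcs that must not be cut receive capacity $1+w(N)$. The first component of $\cX^T\wedge\cU$ is $U\setminus(X\cup\Gamma(X))$, and second components never need to be stored.

Set $\mu(v)=\deg(v)$, so that $\mu(V)=2m$. The network has $O(\mu(U))$ arcs and is built in $O(\mu(U))$ time from the adjacency lists of $U$. Theorem~\ref{thm:main} with $\tau(x)=O(\EC(x))$ and $\delta=0$ gives the first bound. For integer weights the capacities are $O(mW)$, so by~\cite{BCK23} we may take $\tau(x)=x\cdot m^{o(1)}\log W$ for $x\le2m$. This gives the second bound.
\end{proof}

Theorem~\ref{thm:elem} follows by subdividing the edges and applying Lemma~\ref{lem:normal}. Taking $T=R$, the lemma also finds a minimum weight vertex separator for an independent set $R$ whose own vertices may not be removed.

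\section{Hypergraph Connectivity}\label{sec:hyper}

Let $H=(V,E)$ be a hypergraph with nonnegative weights $w$ and total size $p=\sum_{e\in E}|e|$. For $X\subseteq V$, let $\partial(X)$ be the set of hyperedges that meet both $X$ and $V\setminus X$. We again assume that no vertex is isolated.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $G$ be the bipartite incidence graph of $H$, with terminals $V$ and non-terminals $E$, where the non-terminal $e$ has weight $w(e)$. This is a normal instance with $p$ edges. If $X\subseteq V$ separates two vertices of $R$, then removing $\partial(X)$ disconnects them in $G$. Conversely, suppose that removing $Z\subseteq E$ disconnects $r$ from $r'$ in $G$, and let $X$ be the set of vertices of $H$ in the component of $r$. Then $r\in X$, $r'\notin X$ and $\partial(X)\subseteq Z$. The two problems thus have the same optimum, and a minimum separator yields a minimum cut in linear time. Now apply Lemma~\ref{lem:normal}.
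\end{proof}

\section{Submodular functions without symmetry}\label{sec:lower}

Fleischmann, Li, Saranurak and Wang~\cite{FLSW26} recently gave a randomized reduction from global minimum cut in directed graphs to maximum flows of near-linear total size. One may ask whether Theorem~\ref{thm:sfm} similarly extends to submodular functions that are not symmetric. We show that it does not extend as a black-box reduction.

An \textbf{interval query} specifies sets $A\subseteq U\subseteq V$. It returns a minimizer of $f$ over $\{X:A\subseteq X\subseteq U\}$ and its value, with ties broken by a fixed order on sets. Its size is $|U\setminus A|+1$. A value query is the case $A=U$. For symmetric $f$, Theorem~\ref{thm:main} with $\tau(x)=O(x)$ finds a nontrivial minimizer using interval queries of total size $O(n\log^3n)$. The next proposition is a variant, for interval queries, of the quadratic lower bound for value queries due to Graur, Pollner, Ramaswamy and Weinberg~\cite{GPRW20}.

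\begin{proposition}\label{prop:lower}
Let $n\ge3$. Suppose that a randomized algorithm always makes interval queries of total size at most $s$, and finds a nontrivial minimizer of every submodular function on $n$ elements with probability at least $2/3$. Then $s\ge\frac23\binom n2-1$.
\end{proposition}

\begin{proof}
Let $f_0(X)=n\min\{|X|,2\}-|X|$. For a two-element set $P$, let $f_P$ agree with $f_0$ except that $f_P(P)=n-2$. Each of these functions is $n$ times a matroid rank function minus $|X|$, and so is submodular. For $f_P$, the matroid has rank two and $P$ is its only parallel pair. Singletons have value $n-1$, and every set other than $P$ with at least two elements has value at least $n$. Hence $P$ is the unique nontrivial minimizer of $f_P$.

A query with $A=\emptyset$ returns $\emptyset$ for all of these functions. A query with $A\ne\emptyset$ can distinguish $f_P$ from $f_0$ only if $A\subseteq P\subseteq U$, and this holds for at most $|U\setminus A|+1$ pairs $P$. Fix the random choices and run the algorithm on $f_0$. For all but at most $s$ pairs $P$, the run on $f_P$ is identical and has the same output. The algorithm is therefore correct for at most $s+1$ pairs. Averaging over the random choices gives $s+1\ge\frac23\binom n2$.
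\end{proof}

\end{document}
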